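\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{\sc Proposition}
\newtheorem{lemma}[proposition]{\sc Lemma}
\newtheorem{theorem}[proposition]{\sc Theorem}
\newtheorem{definition}[proposition]{\sc Definition}

\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ff}{\mathbf f}
\newcommand{\RPsi}{\mathrm R\Psi}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\HH}{\mathrm H}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Vanishing cycles and smooth points of local models}
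\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

To a reductive group $G$ over a $p$-adic field, a parahoric model $\cG$ of $G$
and a minuscule coweight $\mu$, one attaches a projective degeneration $M$ of
the flag variety of type $\mu$, called the local model
\cite{PZ,AGLR}. Integral models of Shimura varieties with parahoric level,
such as those of \cite{KP}, are \'etale locally isomorphic to schemes of this
kind. Their singularities and their nearby cycles $\RPsi$ can therefore be read
off from $M$.

At a point where $M$ is smooth there are no vanishing cycles. For an arbitrary
degeneration the converse is false. This leads to two questions. Which points of
$M$ are smooth? Do vanishing cycles detect all the other points?

The first question has been answered in two special situations.
X.~He, G.~Pappas and M.~Rapoport \cite{HPR} listed the tamely ramified local
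models which are smooth everywhere, and T.~Haines and T.~Richarz \cite{HRs}
listed the smooth Schubert varieties in twisted affine Grassmannians. Both lists
contain an example, due to K.~Arzdorf and Richarz \cite{Arz}, in which the smooth
locus is larger than the open orbit. At special parahoric level the special
fibre of $M$ is a single Schubert variety, and for tame groups the smooth loci
of such varieties are the subject of work of M.~Besson and J.~Hong \cite{BH} and
of Pappas and R.~Zhou \cite{PZh}.

As for the second question, the semi-simple trace of Frobenius on
$\RPsi(\mathbb Q_\ell)$ is known in general \cite{HRt,AGLR}. But rational
coefficients do not suffice: N.~Kr\"amer's computation \cite{Kra} for ramified
unitary groups of signature $(1,n-1)$ gives, for $n$ odd, a singular point
without rational vanishing cycles.

In this article we answer both questions for $p$ odd. The group and the
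parahoric level are arbitrary, and no tameness is assumed.

\medskip
\noindent{\bf Main Theorem} {\em Let $p\neq2$ and let $x$ be a geometric point of
the special fibre of $M$. Then $M$ is smooth at $x$ if and only if}
$$\RPsi(\FF_2)_x=\FF_2 .$$

Theorem \ref{main} below also describes the smooth points by a condition on
roots. If $G_{\rm ad}$ has no odd ramified unitary factor, we prove for every
$p$ that the Euler characteristic of $\RPsi_x$ already detects smoothness; this
case is a short consequence of the known constant term formula. The one case
that we do not treat is that of odd ramified unitary factors at $p=2$.

The role of the prime $2$ is explained by our second result (Theorem \ref{real}).
It extends Kr\"amer's computation to all signatures and to torsion coefficients:
for a ramified unitary group at self-dual level, every stalk of $\RPsi$ is the
cohomology of a {\em real} Grassmannian. In particular, $2$ cannot be replaced by
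an odd prime in the Main Theorem.

The proof uses the action of a maximal split torus on $M$. Hyperbolic
localization, used as in \cite{HRt,AGLR}, gives the Euler characteristic of the
stalks. Smith theory then reduces the vanishing of cycles modulo $2$ to a
question on the Bruhat--Tits tree of ${\rm SU}_3$; its compatibility with nearby
cycles is an idea of D.~Treumann \cite{Tre}. In the other direction we decompose
$M$ locally as the product of an affine space and a local model for a Levi
subgroup. That torsion in stalks can detect singularities was shown, for Schubert
varieties, by D.~Juteau and G.~Williamson \cite{JW}.

\section{Local models}

\subsection{Notation}

Our statements are geometric, so we work over a finite extension $F$ of the
completed maximal unramified extension of $\mathbb Q_p$. Its residue field $k$ is
algebraically closed. Let $\Gamma$ be the absolute Galois group of $F$.

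Let $G$ be a connected reductive group over $F$. It is quasi-split. Let $S$ be a
maximal split torus and let $T$ be its centralizer. We write $\Phi$ for the set of
absolute roots of $T$ and $\Sigma$ for the set of relative roots of $S$. For
$a\in\Sigma$, the set $\Phi_a$ of absolute roots restricting to $a$ is a
$\Gamma$-orbit, and $\Phi$ is the union of the $\Phi_a$. If $2a\notin\Sigma$, the
elements of $\Phi_a$ are pairwise orthogonal. If $2a\in\Sigma$, the root $a$ is
called multipliable, and $\Phi_a$ is a basis of a root system of type
$A_2\times\cdots\times A_2$; see \cite[\S4.1]{BT}.

Let $\ff$ be a facet in the apartment of $S$ and let $\cG$ be the corresponding
parahoric group scheme. The torus $S$ extends to a split subtorus of $\cG$. We
write $\Sigma_\ff\subset\Sigma$ for the root system of the reductive quotient of
$\cG_k$. If $L$ is the centralizer of a subtorus of $S$, then
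$L(F)\cap\cG(\cO_F)=\cL(\cO_F)$ for a parahoric model $\cL$ of $L$. This applies
in particular to $L=T$.

We fix a conjugacy class $\mu$ of minuscule cocharacters of $G$, and we write
$\Omega\subset X_*(T)$ for the corresponding orbit of the absolute Weyl group.
For $\lambda\in\Omega$, let $\lambda^\natural\in X_*(S)\otimes\mathbb Q$ be its
average under $\Gamma$. The $T$-fixed points $x_\lambda$ of the flag variety $X$
of type $\mu$ are indexed by $\Omega$. We choose signs so that the weights of the
tangent space at $x_\lambda$ are the roots $\alpha$ with
$\pair\alpha\lambda=1$. Let $d=\dim X$.

\subsection{Recollections}

We use the following properties of the local model $M=M_{\cG,\mu}$. They are
proved in \cite{AGLR}, except for some cases of reducedness at small primes,
which are proved in \cite{GL}.

\begin{itemize}
\item[(M1)] $M$ is flat and projective over the ring of integers of the reflex
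field. Its generic fibre is $X$, its special fibre $M_k$ is reduced, and $\cG$
acts on it. It is functorial in $(\cG,\mu)$ and compatible with products. Up to
extension of the base, it does not change on passing to the adjoint group.
\item[(M2)] The perfection of $M_k$ is identified, functorially and
equivariantly, with the $\mu$-admissible locus in the affine flag variety of
$\cG$. In particular $M(k)$ is a finite union of $\cG(\cO_F)$-orbits in a single
connected component of $G(F)/\cG(\cO_F)$.
\end{itemize}

Let $K/F$ be a finite Galois extension splitting $G$, and put $\cO=\cO_K$. We
base change all local models to $\cO$. This affects neither smoothness nor nearby
cycles, and by (M1) the schemes so obtained are normal. For $\Lambda=\ZZ/\ell^i$
with $\ell\neq p$, we write $\RPsi^M(\Lambda)$, or simply $\RPsi(\Lambda)$, for
the geometric nearby cycles of the constant sheaf. This complex is
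$\cG_k$-equivariant, because $\cG$ is smooth.

By the Bruhat decomposition, $M_k$ has finitely many $S$-fixed points, and each
orbit contains one. It is thus enough to study $M$ at these points.

Let $L$ be as above and let $\lambda\in\Omega$. We write $M_{L,\lambda}$ for the
local model of $(\cL,\lambda)$. The morphism $M_{L,\lambda}\to M$ identifies the
generic fibre with $L\cdot x_\lambda$. It is injective on $k$-points by (M2), so
it is finite.

Taking $L=T$, we see that $x_\lambda$ specializes to the point $w_\lambda$ defined
by an element $t_\lambda\in T(F)$. Here $t_\lambda$ represents the class of
$\lambda$ under the Kottwitz isomorphism $X_*(T)_\Gamma\simeq T(F)/\cT(\cO_F)$,
normalized with the appropriate sign. In particular, $w_\lambda=w_{\lambda'}$ if
and only if $\lambda$ and $\lambda'$ have the same image in $X_*(T)_\Gamma$. The
usual count of affine roots gives
\begin{equation}\label{dim}
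\dim(\cG_k\cdot w_\lambda)
=\sum_{\alpha\in\Phi}\max\bigl(0,\pair\alpha{\lambda^\natural}\bigr)
=\sum_{a\in\Sigma}\max\Bigl(0,\sum_{\alpha\in\Phi_a}\pair\alpha\lambda\Bigr).
\end{equation}
The term indexed by $a$ is the contribution of the affine roots with gradient
$a$, up to a global choice of sign.

\subsection{Mixed roots}

\begin{definition}
Let $\lambda\in\Omega$.
\begin{itemize}
\item A root $a\in\Sigma$ is {\em mixed} for $\lambda$ if $\lambda$ takes both
values $1$ and $-1$ on $\Phi_a$.
\item $\lambda$ is {\em isolated} if no other element of $\Omega$ has the same
image in $X_*(T)_\Gamma$.
\item $\lambda$ is {\em adapted} to $\ff$ if it is isolated and
$2a\in\Sigma_\ff$ for every root $a$ which is mixed for $\lambda$.
\end{itemize}
\end{definition}

\begin{lemma}\label{open}
If no root is mixed for $\lambda$, then the orbit of $w_\lambda$ is open in
$M_k$. The scheme $M$ is smooth along every open orbit.
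\end{lemma}

\begin{proof}
Without mixed roots, the right side of (\ref{dim}) counts the roots with
$\pair\alpha\lambda=1$, so it equals $d$. An orbit of dimension $d$ is open in one
irreducible component of $M_k$ and meets no other, hence it is open. An open orbit
is reduced by (M1), and therefore smooth. Finally, $M$ is flat.
\end{proof}

\begin{lemma}\label{mixed}
Let $\lambda$ be isolated and let $a$ be mixed for $\lambda$. Then $a$ is
multipliable, and $\lambda$ is non-zero on exactly two elements $\alpha,\beta$ of
$\Phi_a$. They span a factor $A_2$, and we may assume that
$\pair\alpha\lambda=1$ and $\pair\beta\lambda=-1$. In particular
$\pair a{\lambda^\natural}=0$.
\end{lemma}

\begin{proof}
Let $\alpha,\beta\in\Phi_a$ be any roots with $\pair\alpha\lambda=1$ and
$\pair\beta\lambda=-1$. If they were orthogonal, then
$s_\alpha s_\beta\lambda=\lambda-\alpha^\vee+\beta^\vee$ would be a second element
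of $\Omega$ with the same image in $X_*(T)_\Gamma$, since $\alpha^\vee$ and
$\beta^\vee$ are conjugate under $\Gamma$. So they span a factor $A_2$. Every other
element of $\Phi_a$ is orthogonal to both of them. By the same argument, $\lambda$
vanishes on it.
\end{proof}

\section{Statement of the main result}

\subsection{The smoothness criterion}

\begin{theorem}\label{main}
Let $x\in M(k)$.
\begin{enumerate}
\item Assume $p\neq2$. The following conditions are equivalent.
\begin{itemize}
\item[(a)] $M$ is smooth at $x$.
\item[(b)] $\RPsi(\FF_2)_x=\FF_2$.
\item[(c)] $x$ lies in the orbit of $w_\lambda$ for some $\lambda$ adapted to
$\ff$.
\end{itemize}
\item Assume that $\Sigma$ is reduced, and let $p$ and $\ell\neq p$ be arbitrary.
Then $M$ is smooth at $x$ if and only if $\chi(\RPsi(\FF_\ell)_x)=1$, and this
holds if and only if the orbit of $x$ is open.
\end{enumerate}
\end{theorem}

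We deduce the theorem from three propositions, which are proved in Sections 4, 5
and 6.

\begin{proposition}\label{euler}
For every $S$-fixed point $w\in M(k)$ and every $\ell\neq p$, we have
$$\chi(\RPsi(\FF_\ell)_w)=\#\{\lambda\in\Omega\mid w_\lambda=w\}.$$
\end{proposition}

\begin{proposition}\label{nec}
Assume $p\neq2$. If $\lambda$ is isolated and
$\RPsi(\FF_2)_{w_\lambda}=\FF_2$, then $\lambda$ is adapted to $\ff$.
\end{proposition}

\begin{proposition}\label{suf}
Assume $p\neq2$. If $\lambda$ is adapted to $\ff$, then $M$ is smooth at
$w_\lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $x$ is fixed by $S$. By Proposition \ref{euler}, the Euler
characteristic at $x$ equals $1$ if and only if $x=w_\lambda$ with $\lambda$
isolated.

In part 1, (a) implies (b) by the local acyclicity of smooth morphisms.
Proposition \ref{nec} then shows that (b) implies (c), and Proposition \ref{suf}
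shows that (c) implies (a).

In part 2, smoothness implies $\chi=1$, so that $x=w_\lambda$ with $\lambda$
isolated. By Lemma \ref{mixed} such a $\lambda$ has no mixed root. Lemma
\ref{open} gives the two remaining implications.
\end{proof}

\subsection{An example}

Let $p\neq2$, let $G$ be the ramified group ${\rm PU}_{2m+1}$, and let $\mu$ have
signature $(r,2m+1-r)$ with $1\leq r\leq m$. Then $\Omega$ is the set of vectors
$(\lambda_i)_{-m\leq i\leq m}$ with $r$ entries equal to $1$ and all others equal
to $0$. The image of $\lambda$ in $X_*(T)_\Gamma=\ZZ^m$ is
$(\lambda_i-\lambda_{-i})_{i>0}$.

The isolated vectors which have a mixed root are those with $\lambda_0=1$ and
$\lambda_i\lambda_{-i}=0$ for all $i>0$. Their mixed roots correspond to the
$m-r+1$ pairs $\{i,-i\}$ on which $\lambda$ vanishes. Hence $M$ has smooth points
outside the open orbits exactly when the reductive quotient of $\cG_k$ has a
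factor ${\rm Sp}_{2h}$ with $h\geq m-r+1$, whose long roots are divisible in
$\Sigma$. By (\ref{dim}), these points form orbits of codimension $2(m-r+1)$ in
$M_k$. For $r\geq2$ they occur at non-special levels as well.

\section{Proof of Proposition \ref{euler}}

Choose $\nu\in X_*(S)$ on which no root vanishes, and let $\Gm$ act on $M$ through
$\nu$. As $M$ is normal, it is covered by $\Gm$-stable affine open subsets
\cite{Sum}. On each fibre the $\Gm$-fixed points are the $S$-fixed points, so the
fixed scheme is finite over $\cO$. Let $M^+_w\subset M_k$ be the attractor of $w$.
The attractor of $x_\lambda$ in $X$ is an affine space, say of dimension
$n_\lambda$.

By a theorem of Richarz \cite{Ric}, the hyperbolic localization functor (restriction
to the attractor, followed by direct image with compact support to the fixed
scheme) commutes with nearby cycles on $\Gm$-equivariant complexes. For the
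constant sheaf this reads
\begin{equation}\label{hyp}
\RG_c\bigl(M_w^+,\RPsi(\FF_\ell)\bigr)\simeq
\bigoplus_{w_\lambda=w}\FF_\ell[-2n_\lambda].
\end{equation}
This is the constant term formula of \cite{HRt,AGLR}, with torsion coefficients.

The action contracts $M^+_w$ to $w$, so
$\RG(M_w^+,\RPsi(\FF_\ell))=\RPsi(\FF_\ell)_w$ by the contraction lemma
\cite{Bra}. By a theorem of Laumon \cite{Lau}, the complexes $\RG$ and $\RG_c$
have the same Euler characteristic. The proposition follows. \qed

\section{Proof of Proposition \ref{nec}}

In this section $p\neq2$, and all sheaves have coefficients in $\FF_2$.

\subsection{Smith theory}

\begin{lemma}\label{smith}
Let $Y$ be a flat projective $\cO$-scheme with an action of a finite abelian
$2$-group $A$. Let $w\in Y(k)$ be a fixed point with $\RPsi^Y(\FF_2)_w=\FF_2$.
Then $w$ lies in the closure $\bar Z$ of exactly one connected component $Z$ of
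$Y_K^A$, and $\RPsi^{\bar Z}(\FF_2)_w=\FF_2$.
\end{lemma}

\begin{proof}
The stalk at $w$ is the cohomology of the affine scheme
$Q=Y_{(w)}\times_\cO\bar K$, where $Y_{(w)}$ is the strict localization. The group
$A$ acts on $Q$. The cohomology of $Q^A$ is the direct sum of the non-zero
complexes $\RPsi^{\bar Z}(\FF_2)_w$, taken over the components $Z$ with
$w\in\bar Z$. It is enough to prove that its total dimension is $1$.

By induction on the order of $A$, we need only show the following. If an involution
$\sigma$ acts on a closed subscheme $Q'\subset Q$ whose cohomology has total
dimension $1$, then the cohomology of $Q'^\sigma$ has total dimension $1$.

Let $q:Q'\to Q'/\sigma$ be the quotient map. Let $i$ be the inclusion in
$Q'/\sigma$ of the fixed locus, and let $j$ be that of its complement. There is an
exact sequence
$$0\to j_!\FF_2\to q_*\FF_2\to j_!\FF_2\oplus i_*\FF_2\to0,$$
in which the second map is given by $1+\sigma$ and by restriction. Let $c_n$, $b_n$
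and $f_n$ be the dimensions of $\HH^n$ of $j_!\FF_2$, $q_*\FF_2$ and $i_*\FF_2$.
Then $c_n+f_n\leq b_n+c_{n+1}$.

The scheme $Q'/\sigma$ is a limit of affine $\bar K$-schemes of finite type of
dimension at most $\dim Y_K$. Hence $c_n=0$ for large $n$, by Artin's vanishing
theorem. It follows that all these numbers are finite and that
$\sum f_n\leq\sum b_n=1$. Taking Euler characteristics in the exact sequence shows
that $\sum f_n$ is odd.
\end{proof}

\subsection{Reduction to a tree}

Let $\lambda$ be as in Proposition \ref{nec}, put $w=w_\lambda$, and let $a$ be a
mixed root. We must show that $2a\in\Sigma_\ff$.

Let $L$ be the centralizer of the subtorus $S'=(\ker a)^\circ$, and put
$N=M_{L,\lambda}$. By Lemma \ref{mixed}, the generic fibre of $N$ is a projective
plane. Its $T$-fixed points are $x_\lambda$ and the points $x_{\lambda_\pm}$, where
$$\lambda_-=\lambda-\alpha^\vee,\qquad \lambda_+=\lambda+\beta^\vee .$$
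The torus $S$ acts on the tangent space at $x_\lambda$ with the weights $a$ and
$-a$.

For $n$ large, this plane is a connected component of the fixed locus of
$A=S'[2^n]$ in $X$. The morphism from $N$ to its closure in $M$ is finite and
injective on points. Lemma \ref{smith} therefore gives
\begin{equation}\label{acyc}
\RPsi^N(\FF_2)_w=\FF_2 .
\end{equation}

The reduced building of $L$ is a tree, and $\cL$ corresponds to a facet $\ff_L$ of
it. Since $N(k)$ lies in one component of $L(F)/\cL(\cO_F)$, the map
$g\mapsto g\ff_L$ identifies $N(k)$ with a set of facets. The point $w$ corresponds
to $\ff_L$ itself, because $\pair a{\lambda^\natural}=0$.

The dimension of the orbit of a facet is its distance from $\ff_L$, where for edges
we use the gallery distance. By (\ref{dim}), the points $w_{\lambda_\pm}$ are the
translates of $\ff_L$ by two edges, in the two directions of the apartment. As
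$N_k$ is closed and of dimension $2$, the set $N(k)$ consists of all facets of the
same type as $\ff_L$ at distance at most $2$ from it.

The roots of the reductive quotient of $\cL_k$ are the elements of $\Sigma_\ff$
proportional to $a$. If $2a\notin\Sigma_\ff$, then either $\ff_L$ is an edge, or
$\ff_L$ is a vertex and $a\in\Sigma_\ff$. We show that each case contradicts
(\ref{acyc}).

\subsection{The case of an edge}

Choose $\nu\in X_*(S)$ with $\pair a\nu>0$. The attractor of $w$ in the affine flag
variety of $L$ is the orbit of $w$ under the root group $U_a(F)$. This group fixes
an end of the tree. Let $v$ be the vertex of $\ff_L$ nearer to that end.

The orbit consists of the edges lying at the same height as $\ff_L$ with respect to
the end. Such an edge either contains $v$ or has distance at least $3$ from
$\ff_L$. Thus $D=N_w^+-\{w\}$ is the set of edges at $v$ which are not in the
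apartment. Up to universal homeomorphism, $D$ is a copy of $\Gm$.

The curve $D$ lies in the $\cL_k$-orbit $C$ formed by all edges at $v$ other than
$\ff_L$. The stabilizers on $C$ are connected, so the sheaves
$\mathrm R^n\Psi^N(\FF_2)$ are constant on $C$. The $S$-fixed point of $C$ is none
of the points $w$, $w_{\lambda_+}$, $w_{\lambda_-}$. By Proposition \ref{euler},
the stalks along $C$ have Euler characteristic $0$. They are non-zero in degree
$0$, so their top degree $n$ is at least $1$. It follows that
$$\HH_c^{n+2}\bigl(D,\RPsi^N(\FF_2)\bigr)\neq0 .$$
On the other hand, (\ref{hyp}) gives $\RG_c(N_w^+,\RPsi^N(\FF_2))=\FF_2[-2]$. The
long exact sequence of the pair $(N_w^+,w)$ now shows that
$\mathrm R^{n+1}\Psi^N(\FF_2)_w\neq0$. This contradicts (\ref{acyc}).

\subsection{The case of a vertex}

Assume that $\ff_L$ is a vertex and that $a\in\Sigma_\ff$. Since $p\neq2$, there is
an element $s\in S(\cO_F)$ of $2$-power order with $a(s)=-1$. Its fixed locus in
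the plane $N_K$ has two components: the point $x_\lambda$, and the line $Z$ through
$x_{\lambda_+}$ and $x_{\lambda_-}$.

The complement of $w$ in $N(k)$ is the set of vertices at distance $2$ from
$\ff_L$. It maps continuously and equivariantly to the projective line formed by
the neighbours of $\ff_L$. Since $a\in\Sigma_\ff$, the element $s$ acts on this
line by multiplication by $a(s)=-1$. It therefore fixes only two points of the
line, namely the images of $w_{\lambda_+}$ and $w_{\lambda_-}$.

The special fibre of $\bar Z$ is connected, by Zariski's connectedness theorem. It
is fixed pointwise by $s$, and it contains both $w_{\lambda_+}$ and
$w_{\lambda_-}$. So it cannot lie in the complement of $w$. Thus $w$ lies in the
closures of both components of $N_K^s$. By Lemma \ref{smith}, this contradicts
(\ref{acyc}). Proposition \ref{nec} is proved. \qed

\section{Proof of Proposition \ref{suf}}

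We keep the assumption $p\neq2$. Let $\lambda$ be isolated, and put $w=w_\lambda$
and $t=t_\lambda$. Let $\nu\in X_*(S)$ be a positive multiple of
$\lambda^\natural$. In this section $L$ denotes the centralizer of $\nu$.

\subsection{A product decomposition}

\begin{lemma}\label{product}
For some $e\geq0$, a neighbourhood of $w$ in $M$ is isomorphic to
$\mathbb A^e\times B$, where $B$ is a neighbourhood of $w$ in $M_{L,\lambda}$.
\end{lemma}

\begin{proof}
We may assume $L\neq G$. Let $\Gm$ act through $\nu$. By Lemma \ref{mixed}, a root
$a$ with $\pair a\nu\neq0$ is not mixed. Hence the weights of $\Gm$ on the tangent
space at $x_\lambda$ are non-negative, and the weight $i>0$ has multiplicity
$$e_i=\sum_{\alpha\in\Phi,\ \pair\alpha\nu=i}\pair\alpha\lambda .$$
Put $e=\sum_{i>0}e_i$. This number is positive, because $L\neq G$.

\smallskip
{\em The retraction.} Let $V=\Spec R$ be a $\Gm$-stable affine neighbourhood of
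$w$. It contains $x_\lambda$. The leading term at $x_\lambda$ of a homogeneous
function is a polynomial on the tangent space, of the same weight. Hence the
grading of $R$ is non-negative.

Put $B=\Spec R_0$. This is the fixed scheme of $V$. It is integral, normal and flat
over $\cO$, and there is a retraction $q:V\to B$. The part of $M_{L,\lambda}$ lying
over $V$ is finite and birational over $B$, hence it is isomorphic to $B$.

\smallskip
{\em The unipotent orbit.} Let $\cU$ and $\cU^-$ be the closed smooth subgroup
schemes of $\cG$ which are contracted to the identity by $\nu$ and by $-\nu$. For
$u\in\cU$ and $b\in B$, the point $ub$ tends to $b$ under $\Gm$. So it lies in $V$,
and $q(ub)=b$. For $u\in\cU^-(k)$, the point $uw$ has limits in the affine scheme
$V$ at both $0$ and $\infty$. It is therefore fixed, and equal to $w$.

The element $t$ translates the apartment by $\pm\lambda^\natural$. Conjugation by
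$t$ therefore maps one of the groups $\cU(\cO_F)$ and $\cU^-(\cO_F)$ into itself,
and the image is the stabilizer of $w$ in that group. By the count of affine roots
which gives (\ref{dim}), the orbit of $w$ under that group has dimension $e>0$. So
the group in question is $\cU(\cO_F)$.

By \cite[1.7.6]{BT}, conjugation by $t$ extends to an endomorphism $c$ of $\cU$. The
image $H=c(\cU_k)$ is the reduced stabilizer of $w$, and it has codimension $e$.

Let $\mathfrak u$ be the Lie algebra of $\cU$, graded by $\nu$. Computing the
valuation of the determinant, we find that the cokernel of $dc$ in degree $i$ has
length $e_i$. So the cokernel of $dc_k$ has dimension at most $e_i$ in degree $i$.
It surjects onto $\mathfrak u_k/{\rm Lie}\,H$, which has dimension $e$. Hence
$\mathfrak u_k/{\rm Lie}\,H$ has dimension exactly $e_i$ in degree $i$.

\smallskip
{\em The chart.} The scheme $\cU$ is smooth and affine, with a contracting action
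of $\Gm$. It is thus equivariantly isomorphic to $\mathfrak u$, by a map inducing
the identity on tangent spaces. Let $E\subset\cU$ correspond to a graded direct
summand of $\mathfrak u$ which lifts a complement of ${\rm Lie}\,H$. Then $E$ is an
affine space, on which the weight $i$ has multiplicity $e_i$. The identity is an
isolated point of $E_k\cap H$. By contraction it is the only point.

Consider the equivariant $B$-morphism
$$f:E_\cO\times_\cO B\to V,\qquad (u,b)\mapsto ub .$$
Its fibre over $w$ is a single point. By the graded Nakayama lemma, $f$ becomes
finite after shrinking $B$ around $w$. It is then surjective, for dimension
reasons.

Over the generic point of $B$, the fibre of $q$ is an affine space on which the
weight $i$ has multiplicity $e_i$, by the theorem of Bia\l ynicki-Birula. The degree
of a finite equivariant map between affine spaces with positive weights is the
product of the weights of the target divided by that of the source. So $f$ has
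degree $1$. Since $V$ is normal, $f$ is an isomorphism.
\end{proof}

\subsection{The Levi factor}

It remains to prove the next lemma. For a single unitary group, this is the
smoothness theorem of Arzdorf and Richarz \cite{Arz}. We give an argument which
also covers arbitrary restrictions of scalars.

\begin{lemma}
If $\lambda$ is adapted to $\ff$, then $M_{L,\lambda}$ is a product of projective
spaces over $\cO$.
\end{lemma}

\begin{proof}
By (M1) it suffices to treat one simple factor $J$ of $L_{\rm ad}$ on which
$\lambda$ is non-trivial. Let $\mathcal J$ be its parahoric model and let $N$ be
its local model.

The average $\lambda^\natural$ is central in $L$. So every absolute root of $J$ on
which $\lambda$ is non-zero restricts to a mixed root, and that root is
multipliable by Lemma \ref{mixed}. Hence
$$J={\rm Res}_{F'/F}\,{\rm PU}(V,h),$$
where $V$ is a hermitian space of odd dimension $2j+1$ for a ramified quadratic
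extension $F''/F'$.

The group $J_K$ is a product of copies of ${\rm PGL}_{2j+1}$, indexed by the
embeddings of $F'$. In each copy we use coordinates
$\varepsilon_{-j},\dots,\varepsilon_j$. The roots with multipliable restriction are
the $\pm(\varepsilon_i-\varepsilon_0)$. So each component of $\lambda$ is $0$ or
$\pm\varepsilon_0^\vee$. By Lemma \ref{mixed}, exactly one component is non-zero.
Thus $N_K$ is the space of lines in $V\otimes_{F''}K$ for a suitable embedding of
$F''$, and every multipliable root $a$ of $J$ is mixed.

By hypothesis, all the corresponding roots $2a$ occur in the reductive quotient of
$\mathcal J_k$. The parahoric subgroups of $J$ are described by self-dual lattice
chains \cite{PR}, and this condition singles out the vertex with reductive quotient
of type ${\rm Sp}_{2j}$. Explicitly, let $\Pi$ be a uniformizer of $F''$ with
$\Pi^2\in F'$. After scaling $h$, the group $\mathcal J$ stabilizes a lattice
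$\mathcal V$ with a basis $v_{-j},\dots,v_j$ such that
$$h(v_i,v_{-i})=\Pi^{-1}\quad(i>0),\qquad h(v_0,v_0)=1,$$
and $h(v_i,v_{i'})=0$ for $i+i'\neq0$.

Let $P$ be the space of lines in $\mathcal V\otimes_{\cO_{F''}}\cO$. It is a smooth
$\mathcal J_\cO$-equivariant model of $N_K$. We claim that $N\simeq P$.

Consider the point $y=[v_1]$ of the common generic fibre. Its reduction has an open
orbit in $P_k$. Indeed, ${\rm Sp}_{2j}$ is transitive on the lines of
$\mathcal V/(\Pi\mathcal V+\cO_{F''}v_0)$, and a multipliable root group contains
elements which act modulo $\Pi$ by $v_1\mapsto v_1+cv_0$, for any $c\in k$.

The reduction of $y$ also has an open orbit in $N_k$, by Lemma \ref{open}. This
orbit is dense, because the admissible locus at a special vertex is irreducible.

By the fibrewise criterion, the two orbit maps $\mathcal J_\cO\to N$ and
$\mathcal J_\cO\to P$ defined by $y$ are flat. So both stabilizers are flat, and
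both are equal to the closure of the generic stabilizer. The two images are
therefore isomorphic open subschemes $N^\circ\simeq P^\circ$. Their complements
have codimension at least $2$. An ample line bundle on $N$ restricts on $P^\circ$
to a positive power of $\cO(1)$. Since $N$ and $P$ are normal, the rings of sections
of the two bundles agree. Hence $N\simeq P$.
\end{proof}

Together with Lemma \ref{product}, this proves Proposition \ref{suf}. The proof of
Theorem \ref{main} is complete.

\section{Ramified unitary groups at self-dual level}

\subsection{Statement}

Assume $p\neq2$. Let $K/F$ be a ramified quadratic extension, with a uniformizer
$\pi$ such that $\pi^2\in F$. Let $\mathcal V$ be a self-dual hermitian
$\cO$-lattice of rank $n$. Let $M$ be the local model of signature $(r,n-r)$
attached to $\mathcal V$. It is the flat closure of its generic fibre in the
Grassmannian of rank $n$ summands $\cF\subset\mathcal V\otimes_{\cO_F}\cO$; see
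\cite{Pap,PZ}. The {\em rank} of a point $\cF\in M(k)$ is the rank of $\pi\otimes1$
acting on $\cF$.

\begin{theorem}\label{real}
Let $\Lambda=\ZZ/\ell^i$ with $\ell\neq p$, and let $x\in M(k)$ have rank $m$. Then
for every $q$,
$$\mathrm R^q\Psi(\Lambda)_x\simeq
\HH^q\bigl(\Gr_{r-m}(\mathbb R^{n-2m}),\Lambda\bigr),$$
where the right side is the singular cohomology of the real Grassmannian.
\end{theorem}

For $r=1$ and $m=0$ we find the cohomology of $\mathbb{RP}^{n-1}$, in agreement with
\cite{Kra}. If $n\geq3$ is odd, this point is singular, although it has no vanishing
cycles for any odd $\ell$.

We use the standard chart of \cite[\S4]{Pap}, whose translates under the
automorphisms of $\mathcal V$ cover $M$. It is the closure, in the space $\Sym_n$ of
symmetric matrices over $\cO$, of the $K$-variety of matrices $C$ with $C^2=\pi^2$
for which the eigenvalue $\pi$ has multiplicity $r$. The rank of a $k$-point is the
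rank of $C$. The resolution by complete quadrics used below goes back to G.~Faltings
\cite{Fal} and Pappas \cite{Pap}.

\subsection{A matrix equation}

Let $Y_s$ be the $\cO$-scheme of pairs $(A,B)$ of symmetric $s\times s$ matrices with
$BA=\pi$. The locus $B=0$ in its special fibre is $\Sym_{s,k}$. Let $j$ be the
inclusion in this locus of the open set where $A$ is invertible. The scheme $Y_s$ is
smooth along that open set.

\begin{lemma}\label{matrix}
The adjunction map $\RPsi^{Y_s}(\Lambda)|_{B=0}\to\mathrm Rj_*\Lambda$ is an
isomorphism.
\end{lemma}

\begin{proof}
Let $\widetilde{\Sym}_s\to\Sym_s$ be obtained by blowing up, in turn, the strict
transforms of the loci of rank at most $0,1,\dots,s-2$. Completing squares shows that
$\widetilde{\Sym}_s$ is smooth over $\cO$, and that locally on it
$$A={}^tg\;{\rm diag}(y_1,\,y_1y_2,\,\dots,\,y_1\cdots y_s)\;g,$$
where $g$ is invertible and the $y_i$ are part of a system of \'etale coordinates.

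Let $\widetilde Y$ be the closure of the generic fibre of $Y_s$ in
$Y_s\times_{\Sym_s}\widetilde{\Sym}_s$. Since $B=\pi A^{-1}$ on the generic fibre,
$\widetilde Y$ is obtained locally by adjoining one variable $z$ subject to
$$z\,y_1\cdots y_s=\pi .$$
The inverse image of the locus $B=0$ is the component $z=0$. For a semistable scheme,
the restriction of $\RPsi(\Lambda)$ to a component is the derived direct image of
$\Lambda$ from the complement of the other components. We conclude by proper base
change along $\widetilde Y\to Y_s$.
\end{proof}

\subsection{Proof of Theorem \ref{real}}

Give $\cO^n$ the standard quadratic form. For a rank $r$ summand $U$, let
$A_U:U\to U^*$ be the restriction of the form. The map $U\mapsto A_U$, from the
Grassmannian to the stack $[\Sym_r/{\rm GL}_r]$, is smooth. Indeed, the ambient form
is non-degenerate and $2$ is invertible.

Let $R$ be the scheme of pairs $(U,B)$, where $B:U^*\to U$ is symmetric and
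$BA_U=\pi$. It is smooth over $[Y_r/{\rm GL}_r]$. Regarding $B$ as a symmetric
$n\times n$ matrix, we obtain a proper morphism
$$\rho:R\to\Sym_n,\qquad (U,B)\mapsto 2B-\pi .$$
On the generic fibre, $B/\pi$ is the orthogonal projection onto $U$. So $\rho$
identifies the generic fibre of $R$ with that of the chart of $M$, and
$$\RPsi^M(\Lambda)_x=\RG\bigl(\rho^{-1}(x),\RPsi^R(\Lambda)\bigr).$$

Let $W\subset k^n$ be the image of the matrix $x$. It is isotropic of dimension $m$,
and
$$\rho^{-1}(x)_{\rm red}=\{U\mid W\subset U\subset W^\perp\}
=\Gr_{r-m}(W^\perp/W).$$
Near a point of this fibre we can write $B=1_m\oplus B'$, \'etale locally and in a
suitable basis. The equation $BA=\pi$ then says that $A=\pi1_m\oplus A'$ with
$B'A'=\pi$. Thus $R$ is locally smooth over $[Y_{r-m}/{\rm GL}_{r-m}]$.

On the fibre we have $B'=0$, and $A'$ is the form induced on $U/W$. The map
$U\mapsto A'$ is smooth on the fibre, by the first paragraph applied to $W^\perp/W$.
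By Lemma \ref{matrix} and smooth base change, the restriction of $\RPsi^R(\Lambda)$
to the fibre is the derived direct image of $\Lambda$ from the open set $Z_k$ of
non-degenerate subspaces. Hence
$$\RPsi^M(\Lambda)_x=\RG(Z_k,\Lambda).$$

The scheme $Z$ of non-degenerate subspaces is defined over $\cO$. Pulling back
$\widetilde{\Sym}_{r-m}$ to the Grassmannian gives a smooth compactification of $Z$
whose boundary has normal crossings relative to $\cO$. So $Z_k$ has the same
cohomology as the corresponding complex variety
$${\rm O}_{n-2m}(\mathbb C)\big/
\bigl({\rm O}_{r-m}(\mathbb C)\times{\rm O}_{n-r-m}(\mathbb C)\bigr).$$
Passing to maximal compact subgroups, we see that this variety is homotopy equivalent
to $\Gr_{r-m}(\mathbb R^{n-2m})$. \qed

\end{document}
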